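\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\sG}{\mathsf G}
\newcommand{\sK}{\mathsf K}
\newcommand{\sL}{\mathsf L}
\newcommand{\T}{{\mathsf T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\avg}{avg}

\begin{document}
\title{\bf The thirty-eight symmetry classes of non-Hermitian random matrices and their scaling limits}
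\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in each of the thirty-eight symmetry classes of non-Hermitian matrices the eigenvalues near the origin have a universal scaling limit. The free entries may have any symmetric distribution with finite moments. In every class the limit is the zero set of a random entire function $\det(I-z\Lambda^{-1}B)$, where $\Lambda$ is built from the smallest singular values and $B$ is an infinite Gaussian matrix. For real matrices this zero set is the Pfaffian process of Borodin and Sinclair.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the way symmetry determines the local eigenvalue statistics of a non-Hermitian random matrix. Borodin and Sinclair \cite{BS} (see also \cite{FN}) computed the scaling limits of the real Ginibre ensemble. Away from the real axis they found the limits of the complex ensemble, while on the axis the relation $X=\overline X$ produces a new process. This relation defines one of thirty-eight symmetry classes \cite{BL,KSUS}. Numerical work predicts that every class has a universal limit at the origin, the one point fixed by all the symmetries. Three of these limits should describe the bulk \cite{HKKU}, seven the neighborhood of the real axis \cite{X}, and twenty-eight should be special to the origin \cite{XSK}. Our goal is to prove that all thirty-eight limits exist and are universal, and to give one formula for them.

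Exact results are available for the Gaussian ensembles of a few classes; see \cite{BF,KR}. For independent real or complex entries, universality was proved under moment matching in \cite{TV2}, and without it in \cite{CES,MO,Os,DY}. Chen, Xiao, Liu and Ryu \cite{CXLR} recently proposed an analytic continuation from Hermitian to non-Hermitian statistics in ten classes. For most classes we could not locate a proof that the limit exists, even for Gaussian entries. Random entire functions arise as limits of characteristic polynomials in \cite{KV}, for the complex Ginibre ensemble, and in \cite{CNN}, for unitary matrices.

We use neither a joint eigenvalue density nor Dyson Brownian motion. Instead we study a fixed corner of the resolvent of the Hermitized matrix. Adding a row and a column acts on this corner by a M\"obius transformation. In the limit the corner is rotation invariant both before and after that step, and the two rotation groups generate a much larger compact group. This nearly determines the law of the corner. In ten classes, among them the pseudo-Hermitian and the real pseudo-symmetric matrices, the Hermitization is of Wigner--Dyson type (see the tables in \cite{KR}), and a central phase remains free. We show that the phase is uniform, ultimately because $\sum 1/k$ diverges. The spectral parameter is then restored by a central limit theorem.

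Several ideas come from earlier work. Tao and Vu \cite{TV1} read off small singular values from a sample of the inverse. The matrix Cauchy law is familiar from \cite{Br,AW}, its relation to the sine process from \cite{BO}, and its behavior under taking corners from \cite{Ne}. Appendix~\ref{app} is a version of the optimal-scale local law of \cite{CMS}. Tightness through $L^2$ bounds on coefficients follows \cite{BCG}.

We treat the origin only, and only sizes for which no zero eigenvalue is forced. The entries must be symmetric, and we do not obtain closed forms for correlation functions.

Section~\ref{sec:class} introduces a general family of symmetric ensembles, and Section~\ref{sec:ex} shows that it contains the Hermitizations of all thirty-eight classes. Section~\ref{sec:modes} sets up the spectral decomposition. The limit theorems are stated in Section~\ref{sec:lim} and proved in Section~\ref{sec:proofs}. The appendix contains the resolvent estimate.

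\section{Wigner Matrices Associated to a Finite Group}\label{sec:class}

Let $\Gamma\subset O(D)$ be a finite group containing $-I$, with $\tr\gamma=0$ for $\gamma\ne\pm I$. Let $\epsilon:\Gamma\to\{\pm1\}$ be a character, and set
\[
\cA=\{a\in\R^{D\times D}:\gamma a\gamma^{-1}=a\ \ \forall\gamma\},\qquad
\cV=\{h\in\R^{D\times D}:\gamma h\gamma^{-1}=\epsilon(\gamma)h\ \ \forall\gamma\}.
\]
We assume that $\cV$ contains a symmetric orthogonal matrix $\tau$. Then $\cV=\tau\cA=\cA\tau$.

Let $\cH_n$ be the space of real symmetric matrices made of $n\times n$ blocks from $\cV$. Let $\sK_n$ be the group of orthogonal matrices made of $n\times n$ blocks from $\cA$. Block indices are called \emph{sites}. A $D\times D$ matrix $c$ acts on $\R^{nD}$ as $I_n\otimes c$, and we keep the letter $c$ for this action.

A random element $h$ of $\cV$ or $\cA$ is \emph{isotropic} if it has mean zero, all its moments are finite, its covariance is a multiple of the identity for the Frobenius inner product, and $\E\|h\|_F^2=D$. A \emph{Wigner matrix} is a random matrix
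\[
H=n^{-1/2}(h_{xy})_{x,y=1}^n\in\cH_n
\]
whose blocks $h_{xy}$, $x\le y$, are independent, with laws not depending on $n$. Those with $x<y$ are copies of an isotropic $h$ with $h^\T\overset d=h$. Those with $x=y$ are copies of a block $h_0$ with all moments finite.

An element $g\in\sK_1$ is a \emph{flip} for $H$ if $gh\overset d=h\overset d=hg^\T$ and $gh_0g^\T\overset d=h_0$. Given a flip, let $\cE$ be the space of complex symmetric $D\times D$ matrices $E$ with $g^\T Eg=-E$, and put
\[
F_n(E)=\frac{\det(H-n^{-1/2}E)}{\det H},\qquad E\in\cE .
\]
Here and below, a ratio of determinants is set to $1$ if its denominator vanishes. We will see that this happens with probability $o(1)$.

\section{Examples}\label{sec:ex}

For a square matrix $X$ with $n$ sites we write $f_n(z)=\det(X-z)/\det X$. We use the matrices
$P_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and
$P_3=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$.

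\subsection{Real Matrices}\label{sec:real}

Let $X\in\R^{n\times n}$ have i.i.d.\ symmetric entries of variance one with finite moments. Then $n^{-1/2}\left(\begin{smallmatrix}0&X\\X^\T&0\end{smallmatrix}\right)$ is a Wigner matrix for $D=2$, $\Gamma=\{\pm I,\pm P_3\}$ and $\epsilon(P_3)=-1$. The matrix $P_3$ is a flip, and $F_n(zP_1)=f_n(z)^2$.

\subsection{The Thirty-Eight Classes}

A \emph{string} is, up to sign, a tensor product of factors $I,P_1,P_3,P_1P_3$. Let $d$ be a power of $2$. A \emph{symmetry class} is a list of relations
\begin{equation}\label{eq:rel}
X=\pm\,uX^\sharp u^{-1},\qquad X^\sharp\in\{X,\ \overline X,\ X^\T,\ X^*\},
\end{equation}
imposed on $X\in\C^{nd\times nd}$, where each $u$ is a $d\times d$ string. We require that the relations force neither $X=X^*$ nor $X=-X^*$ for all $n$, and that they have an invertible solution for $n=1$.

The thirty-eight classes are distinguished by the types and signs of the relations, and by the signs with which the symmetries square and commute. Their standard Pauli matrix representatives have the form \eqref{eq:rel}; see \cite{BL,KSUS,XSK}. For example, $X=X^\T$ gives complex symmetric matrices, and $X=P_3X^*P_3$ gives pseudo-Hermitian matrices.

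The relations make certain real and imaginary parts of entries vanish, and make others equal up to sign. A \emph{random matrix of the class} is obtained by taking the remaining free parameters to be independent copies of a symmetric real variable $\xi$ with all moments finite. We scale $\xi$ so that an off-diagonal $d\times d$ block has $\E\|X_{12}\|_F^2=d$.

\begin{prop}\label{prop:herm}
To each symmetry class one can associate $\Gamma,\epsilon,g$ and $E_*\in\cE$ with the following property. For every random matrix $X$ of the class there is a Wigner matrix with flip $g$ such that $F_n(zE_*)=f_n(z)^2$.
\end{prop}

\begin{rem}
If the relations have any nonzero solution, doubling $d$ produces an invertible solution for $n=1$. Indeed, in the proof of the proposition $\R^D$ and its twist by $\epsilon$ have the same character. So $\cV$ contains an orthogonal matrix $t$, and $\left(\begin{smallmatrix}0&t\\t^\T&0\end{smallmatrix}\right)\in\cH_2$.
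\end{rem}

\section{Modes and Amplitudes}\label{sec:modes}

Invertible matrices are dense in $\cH_n$. Taking a limit of their signs, we can write any $H\in\cH_n$ as $H=J|H|=|H|J$, with $J\in\cH_n$ and $J^2=I$. Together, $\Gamma$ and $J$ represent the finite group $\widetilde\Gamma$ obtained by adjoining to $\Gamma$ an involution $J$ with $J\gamma J=\epsilon(\gamma)\gamma$. This representation commutes with $|H|$.

Fix one model of each irreducible orthogonal representation of $\widetilde\Gamma$. Then $\R^{nD}$ is the orthogonal sum of the images of equivariant isometries $\iota_j:\sigma_j\to\R^{nD}$, where $\sigma_j$ is irreducible and
\[
nH\iota_j=\iota_j\,s_jJ,\qquad 0\le s_1\le s_2\le\cdots .
\]
We call the pairs $(s_j,\sigma_j)$ the \emph{modes}, and we write $\Lambda=\bigoplus_j s_jJ$. Let $e_x:\R^D\to\R^{nD}$ be the inclusion of site $x$. The \emph{amplitude} at $x$ is the sequence $\psi_x$ with terms
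\[
\psi_{xj}=\sqrt n\,e_x^\T\iota_j\in\Hom_\Gamma(\sigma_j,\R^D).
\]
Writing $\avg_x$ for the average over sites, we have
\begin{equation}\label{eq:orth}
\avg_x\psi_{xi}^\T\psi_{xj}=\delta_{ij}I .
\end{equation}
We choose the decomposition after a uniformly random relabeling of the sites. For a Wigner matrix the $\psi_x$ are then exchangeable given the modes.

A \emph{standard amplitude} is a sequence $\varphi$ of independent centered Gaussian elements $\varphi_j\in\Hom_\Gamma(\sigma_j,\R^D)$, with covariance $D/\dim\cA$ times the identity. One obtains it by restricting a row of independent isotropic Gaussian blocks from $\cA$ to orthogonal copies of the $\sigma_j$. In particular $\E\varphi_i^\T\varphi_j=\delta_{ij}I$.

\section{Scaling Limits at the Origin}\label{sec:lim}

\subsection{The Hermitian Limit}

\begin{thm}\label{thm:modes}
For a Wigner matrix, the arrays $(s_j,\sigma_j,\psi_{xj})_{x,j\ge1}$ are tight in the product topology as $n\to\infty$. In every limit point:
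\begin{enumerate}
\item $s_1>0$ and $s_j\to\infty$ almost surely;
\item given the modes, the $\psi_x$ are independent standard amplitudes;
\item the law of the multiset $\{(s_j,\sigma_j)\}$ depends only on $(\Gamma,\epsilon)$.
\end{enumerate}
\end{thm}

\begin{rem}
Taking Gaussian blocks identifies the limiting modes with the classical zero-energy limits of the ensembles of \cite{AZ}. The third statement is proved in \cite{TV1} for singular values of real and complex i.i.d.\ matrices, and in \cite{BEYY} for ordinary Wigner matrices.
\end{rem}

\subsection{The Limiting Determinant}

Given the limiting modes, let $B_{ij}(E)$ be centered jointly Gaussian blocks with the same covariances as $\varphi_i^\T E\varphi_j$, for real $E\in\cE$. (The latter are centered because $g\varphi\overset d=\varphi$.) Extend $B$ to $\cE$ by complex linearity. Let $\Lambda_T$ and $B_T$ be the restrictions to the modes with $s_j\le T$. Spaces of entire functions carry the topology of locally uniform convergence.

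\begin{thm}\label{thm:det}
The limit
\[
F(E)=\lim_{T\to\infty}\det\big(I-\Lambda_T^{-1}B_T(E)\big)
\]
exists in probability, and is an entire function on $\cE$ of order at most $3D$. For every Wigner matrix with flip $g$, the function $F_n$ converges in law to $F$, jointly with the multiset of modes.
\end{thm}

\subsection{The Limiting Eigenvalues}

We can now state the main result.

\begin{thm}\label{thm:main}
Let $X$ be a random matrix of any symmetry class. Then $f_n$ converges in law to the random entire function $f$ determined by
\[
f(0)=1,\qquad f(z)^2=\lim_{T\to\infty}\det\big(I-z\Lambda_T^{-1}B_T(E_*)\big).
\]
The eigenvalues of $X$, with multiplicity, converge in law in the vague topology to the zeros of $f$. There are almost surely infinitely many zeros, and their law does not depend on the distribution of $\xi$.
\end{thm}

\begin{cor}\label{cor:real}
Let $s_1\le s_2\le\cdots$ be the limit in law of $\sqrt n$ times the smallest singular values of an $n\times n$ real Ginibre matrix. Let $b_{ij}$ be independent standard normal variables, independent of the $s_j$. Then the real bulk process of \cite{BS} is the zero set of
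\[
\lim_{T\to\infty}\det\big[\delta_{ij}-z\,b_{ij}/s_i\big]_{s_i,s_j\le T}.
\]
\end{cor}

\section{Proofs}\label{sec:proofs}

Constants may depend on the class and on the entry laws, but not on $n$. We write $\|Y\|_p=(\E\|Y\|^p)^{1/p}$.

\subsection{The Proof of Proposition~\ref{prop:herm}}

Let $X_\R$ be $X$ regarded as a real matrix of size $2nd$. Set $D=4d$ and
\[
H=n^{-1/2}\begin{pmatrix}0&X_\R\\X_\R^\T&0\end{pmatrix},\qquad
E(z)=\begin{pmatrix}0&(zI_d)_\R\\(zI_d)_\R^\T&0\end{pmatrix}.
\]
A symmetric matrix has this form exactly when it anticommutes with the string $\gamma_0=\diag(I,-I)$ and commutes with the string $\gamma_1$ given by multiplication by $i$. Complex conjugation is also a string, and $(X^*)_\R=X_\R^\T$. So each relation \eqref{eq:rel} reads $\gamma H\gamma^{-1}=\pm H$ for a string $\gamma$, which swaps the two halves if $X^\sharp$ is $X^\T$ or $X^*$.

Let $\Gamma$ be generated by these strings and $\gamma_0,\gamma_1$, and let $\epsilon$ record the signs. Strings other than $\pm I$ are traceless, and we can take for $\tau$ the sign of an invertible element of $\cH_1$.

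Modulo sign, the strings form a vector space over $\mathbb F_2$ on which commutation is a nondegenerate bilinear form. The string $E(1)$ is not in $\Gamma$, since otherwise the relations would force $X=\pm X^*$. Hence some string $g$ commutes with $\Gamma$ and anticommutes with $E(1)$. It also anticommutes with $E(i)=\gamma_0\gamma_1E(1)$.

Strings are signed permutation matrices which permute the indices by translations of a vector space over $\mathbb F_2$. Thus all orbits of $\Gamma$ on pairs of indices have the same size. The free parameters of $h_{12}$ are therefore its coordinates in a basis of $\cV$ with disjoint supports and equal norms, and $h_{12}$ is isotropic. Transposition, and multiplication by $g$ on either side, are signed permutations of the entries which preserve $\cV$. They permute this basis up to sign, so they preserve the law of $h_{12}$. The same argument applies to conjugation of $h_{11}$ by $g$.

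Finally, for real $a,b$ we have $F_n(aE(1)+bE(i))=|f_n(a+ib)|^4$. For complex $a,b$ the left side is therefore $[f_n(a+ib)\bar f_n(a-ib)]^2$, where $\bar f_n$ has the conjugate coefficients. Take $E_*=\frac12(E(1)-iE(i))$. \qed

\subsection{Limit Points of the Resolvent}

Put $G(\zeta)=(H-\zeta/n)^{-1}$ for $\im\zeta>0$. A \emph{lead} is a column $n^{-1/2}(a_x)_{x\le n}$ of i.i.d.\ isotropic blocks from $\cA$, independent of $H$. Distinct leads are independent. A \emph{probe} is a lead or one of the $e_x$. The amplitude of a probe $v$ is $\psi_{vj}=\sqrt n\,v^\T\iota_j$, so that
\begin{equation}\label{eq:spec}
v^\T G(\zeta)v'=\sum_j\psi_{vj}(s_jJ-\zeta)^{-1}\psi_{v'j}^\T .
\end{equation}
The following estimate is proved in the appendix.

\begin{lemma}\label{lem:local}
For distinct probes $v,v'$, all $L\ge1$ and all $p$,
\[
\|v^\T G(iL)v-iI\|_p\le C_p\big(L^{-1/2}+\min\{1,L/n\}\big),\qquad
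\|v^\T G(iL)v'\|_p\le C_pL^{-1/2}.
\]
\end{lemma}

Taking imaginary parts in \eqref{eq:spec} gives, for $L\ge1$,
\begin{equation}\label{eq:amp}
\Big\|\sum_{s_j\le L}\|\psi_{vj}\|^2\Big\|_p\le C_pL,\qquad
\Big\|\sum_{s_j>L}\|\psi_{vj}\|^2s_j^{-2}\Big\|_p\le C_p/L .
\end{equation}
Averaging over sites and using \eqref{eq:orth}, we get
\begin{equation}\label{eq:count}
\E\,\#\{j:s_j\le L\}\le CL,\qquad \E\sum_{s_j>L}s_j^{-2}\le C/L .
\end{equation}
Let $G^{>T}$ be the part of $H^{-1}$ coming from the modes with $s_j>T$.

\begin{lemma}\label{lem:tail}
For any probes $v,v'$ and $T\ge1$ we have $\|v^\T G^{>T}v'\|_p\le C_p$. This norm tends to $0$ if $T\to\infty$ and $T/n\to0$.
\end{lemma}

\begin{proof}
We have $G^{>T}=\re G(iT)+(n/T)\phi(nH/T)$, where
\[
\phi(\lambda)=\lambda^{-1}\mathbf 1_{|\lambda|>1}-\lambda/(1+\lambda^2).
\]
Since $|\phi(\lambda)|\le(1+\lambda^2)^{-1}$, the second term is dominated by $\im G(iT)$, and the bound follows from Lemma~\ref{lem:local}.

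By the same lemma, the Herglotz function $\zeta\mapsto G(T\zeta)$, compressed to the probes, tends in probability to $iI$ on the imaginary axis. Its spectral measure therefore tends vaguely to $\pi^{-1}I\,d\lambda$. The function $\phi$ is odd, piecewise continuous and $O(|\lambda|^{-3})$, so both terms tend to $0$ in probability. The moment bounds upgrade this to $L^p$.
\end{proof}

We next check tightness. By Lemma~\ref{lem:local}, for large fixed $L$ the quantity
\[
\avg_x\tr\im G_{xx}(iL)=\sum_i\dim\sigma_i\,\frac{L}{s_i^2+L^2}
\]
exceeds $1/2$ with probability close to one. If $s_j>T$, it is at most $Cj/L+CL\sum_{s_i>T}s_i^{-2}$. Choosing $T\gg L\gg j$ and using \eqref{eq:count}, we see that $s_j$ is tight. By \eqref{eq:amp}, so is $\psi_{xj}$.

Fix a limit point. By \eqref{eq:count}, $s_j\to\infty$. Given $H$, a lead has amplitude $n^{-1/2}\sum_xa_x^\T\psi_{xj}$. This has exactly the covariance of a standard amplitude, and \eqref{eq:amp} gives Lyapunov's condition. So in the limit, leads have independent standard amplitudes, which are also independent of the $\psi_x$ given the modes.

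By Lemma~\ref{lem:tail} and \eqref{eq:amp}, the compression of $G(\zeta)$ to $k$ probes converges in law, jointly with these data, to
\begin{equation}\label{eq:R}
\lim_{T\to\infty}\sum_{s_j\le T}\Phi_j(s_jJ-\zeta)^{-1}\Phi_j^\T .
\end{equation}
Here $\Phi_j:\sigma_j\to\R^{kD}$ stacks the $k$ limiting amplitudes, and the limit in $T$ is in probability. The function \eqref{eq:R} is meromorphic on $\C$. Its value at $iL$ tends to $iI$ in probability as $L\to\infty$, so its imaginary part is positive definite on the upper half plane.

We write $R_k(\zeta)$ for \eqref{eq:R} when the $k$ amplitudes are independent and standard. The law of $R_k$ is invariant under conjugation by $\sK_k$.

\begin{lemma}\label{lem:gauss}
In every limit point, the $\psi_x$ are independent standard amplitudes given the modes.
\end{lemma}

\begin{proof}
Delete the first $K$ sites. The deleted columns, multiplied by $\tau$, are leads for the remaining minor, up to a scale factor tending to $1$. Pass to a further subsequence along which the data of the minor converge, and let $R_K'$ be the corresponding function. By Schur's formula, the corner of $G$ on the first $K$ sites converges in law to $-(\tau R_K'\tau)^{-1}$. So the limiting corner is $\sK_K$-invariant.

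Fix $T$ and let $\Psi_x=(\psi_{xj})_{s_j\le T}$, a map from $\bigoplus_{s_j\le T}\sigma_j$ to $\R^D$. Summing the residues in $[-T,T]$, we see that $A_K=(\Psi_x\Psi_y^\T)_{x,y\le K}$ is $\sK_K$-invariant. Exchangeability, \eqref{eq:orth} and \eqref{eq:amp} also give
\begin{equation}\label{eq:gram}
K^{-1}\sum_{x\le K}\Psi_x^\T\Psi_x\to I\quad\text{in probability as }K\to\infty.
\end{equation}

Let $\Xi$ consist of $k$ independent Gaussian leads of length $K$. Then $\Xi^\T\Xi\to I$, and the isometric factor in the polar decomposition of $\Xi$ extends to an element of $\sK_K$. Hence $\Xi^\T A_K\Xi$ converges in law to $A_k$. On the other hand, by \eqref{eq:gram} it converges in law to the analogue of $A_k$ built from independent standard amplitudes $\Psi_x'$.

We can therefore couple the two systems so that $\Psi_x\Psi_y^\T=\Psi_x'(\Psi_y')^\T$ for all $x,y$. By \eqref{eq:gram} the $\Psi_x$ have no common kernel, and neither have the $\Psi_x'$. Thus $\Psi_x=\Psi'_xU$ for an orthogonal map $U$, necessarily $\Gamma$-equivariant. Such a map preserves the standard Gaussian law, so the empirical law of the $\Psi_x$ is almost surely standard Gaussian. De Finetti's theorem completes the proof.
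\end{proof}

\subsection{The Proof of Theorem~\ref{thm:modes}}

It remains to prove that $s_1>0$ and to identify the law of the modes.

\paragraph{The group.}
Let $\sG_k$ be the identity component of the group of unitary $kD\times kD$ matrices with blocks in $\cA+i\cV$. Its Lie algebra is $\mathfrak k+i\cH_k$, where $\mathfrak k$ is the Lie algebra of $\sK_k$. By the Cartan decomposition, the orbit of $I$ under the action $U\cdot S=USU^\T$ is $\cM_k=\exp(i\cH_k)$. Let $\mu_k$ be the invariant probability measure on $\cM_k$. It is also $\sK_k$-invariant.

We identify $R$ with its Cayley transform $S=(I+iR)(I-iR)^{-1}$. Then $\cH_k$ becomes the set of $S\in\cM_k$ with $\det(I+S)\ne0$, which we call \emph{finite} points. In terms of the graph $\{(u,v):v=Ru\}$, a unitary $U$ acts by the real matrix
$\left(\begin{smallmatrix}\re U&-\im U\\ \im U&\re U\end{smallmatrix}\right)$.

Let $\cC$ be the space of symmetric $c\in\cV$ which commute with $\cA$. If $h\in\cV$, then $ch$ and $hc$ lie in $\cA$, so $c^2h=chc=hc^2$. Thus $[c,[c,h]]=0$, and $[c,h]=0$ since $c$ is symmetric. So $i(I_k\otimes\cC)$ is central in the Lie algebra, and its orthogonal complement is an ideal. Let $\sL_k$ be the closure of the connected subgroup belonging to this ideal. It is normal, and $\sG_k=\sL_k\exp(iI_k\otimes\cC)$.

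\begin{lemma}\label{lem:inv}
For $k\ge2$ the law of the function $R_k$ is invariant under $\sL_k$.
\end{lemma}

\begin{proof}
Add a new site to $H$. Its column is $w_1\tau$ for a lead $w_1$. Take $k-1$ further leads $w_2,\dots,w_k$. We compress the new resolvent to the new site and to $w_2,\dots,w_k$, extended by zero. Terms of order $n^{-1/2}$, such as the new diagonal block, do not affect the limit and will be omitted.

This compression sends $u'$ to $v'$ when there is $y\in\C^{nD}$ with
\[
\tau w_1^\T y=u_1',\qquad (H-\zeta/n)y=-w_1\tau v_1'+\sum_{l\ge2}w_lu_l',\qquad v_l'=w_l^\T y\quad(l\ge2).
\]
So its graph is obtained from the graph of the compression of $G$ to $w_1,\dots,w_k$ by the substitution $u_1'=\tau v_1$, $v_1'=-\tau u_1$. This is the action of $U_0=\diag(-i\tau,I,\dots,I)$.

Along a further subsequence, Lemma~\ref{lem:gauss} applies to the larger matrix. It shows that $U_0\cdot R_k$ is of the form \eqref{eq:R} with independent standard amplitudes, and hence is $\sK_k$-invariant. The closed group preserving the law of $R_k$ therefore contains both $\sK_k$ and $U_0^{-1}\sK_kU_0$.

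Its Lie algebra meets that of $\sG_k$ in $\mathfrak k+i\mathfrak q$, where $\mathfrak q\subset\cH_k$ is a $\sK_k$-invariant subspace. Conjugation by $U_0$ turns a $(1,2)$ block $a\in\cA$ into $i\tau a$. Hence $\mathfrak q$ contains every element of $\cH_k$ with zero diagonal blocks.

The orthogonal complement of $\mathfrak q$ is thus a $\sK_k$-invariant space of block diagonal matrices $\diag(c_x)$. Their commutators with $\mathfrak k$ must be block diagonal. This means $c_xa=ac_y$ for all $a\in\cA$ and $x\ne y$, so the complement lies in $I_k\otimes\cC$.
\end{proof}

\paragraph{Absence of zero modes.}
Each $\sL_k$-orbit in $\cM_k$ contains a point $e^{ic}$ with $c\in\cC$. It then contains $e^{i(c+tY)}$ for all real $t$, where $Y\in\cH_k$ has zero diagonal blocks and all other blocks equal to $\tau$. Since $Y$ is invertible and commutes with $c$, some of these points are finite. By analyticity, almost every point of each orbit is finite.

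Let $\Phi_0$ be the restriction of the stacked amplitudes to $\ker\Lambda$. Then
\[
R_k(\zeta)=-\zeta^{-1}\Phi_0\Phi_0^\T+\widetilde R(\zeta),
\]
where $\widetilde R$ is holomorphic at $0$ and $\widetilde R(0)\in\cH_k$. The Cayley transform $S_k(\zeta)$ is meromorphic, and bounded on the upper half plane, so $S_k(0)$ is defined. Its law is $\sL_k$-invariant.

By the law of large numbers, $\Phi_0$ is injective with probability tending to $1$ as $k\to\infty$. On this event, the graph of $R_k(\zeta)$ tends as $\zeta\to0$ to
\[
\{(u,\widetilde R(0)u+\Phi_0y):\Phi_0^\T u=0\}.
\]
The graph of $t\Phi_0J\Phi_0^\T+\widetilde R(0)\in\cH_k$ has the same limit as $t\to\infty$. Thus $S_k(0)\in\cM_k$, and $S_k(0)$ is not finite if $\ker\Lambda\ne0$. An $\sL_k$-invariant measure gives no mass to the non-finite points of $\cM_k$. Hence $s_1>0$ almost surely.

\paragraph{The phase.}
Let $\nu_k$ be the law of $R_k(0)\in\cH_k$. It is $\sL_k$-invariant, and $\nu_{k-1}$ is its image under passing to the corner $R^\circ$ of $R$ on the first $k-1$ sites. We want to show that $\nu_k=\mu_k$. If $\cC=0$, this is already proved. For $c\in\cC$ put
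\[
\chi_c(R)=\exp\big(i\tr(c\arctan R)\big).
\]

\begin{lemma}\label{lem:phase}
For each nonzero $c\in\cC$ there is $\kappa>0$ such that, for all large $k$,
\[
\Big|\int\chi_c(R^\circ)\overline{\chi_c(R)}\,d\mu_k(R)\Big|\le1-\kappa/k .
\]
\end{lemma}

\begin{proof}
We have $\arctan R=-\im\log(I-iR)$ and $(I-iR)^{-1}=(I+S)/2$. Apply Schur's determinant formula on each eigenspace of $c$. The integrand becomes $e^{-i\theta}$, where
\[
\theta=\im\tr\big(c\log(I+S_{kk})\big)=N_{kk}+O(\|PS_{kk}\|^2),\qquad N_{xy}=\tr(c\im S_{xy}),
\]
and $P$ is the projection onto the range of $c$.

The measure $\mu_k$ is invariant under $\diag(e^{it_xc})$, which multiplies $S_{xx}$ by $e^{2it_xc}$. Choose the $t_x$ independent, with $\E e^{2it_x\lambda}=0$ for every nonzero eigenvalue $\lambda$ of $c$. This shows that $\E PS_{kk}=0$ and $\|\avg_xPS_{xx}\|_4\le Ck^{-1/2}$.

The measure is also invariant under $O(k)\otimes I$. Concentration on the sphere, applied to $v\mapsto\sum v_xv_yS_{xy}$, gives $\|S_{kk}-\avg_xS_{xx}\|_4\le Ck^{-1/2}$. Hence
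\begin{equation}\label{eq:S4}
\|PS_{kk}\|_4\le Ck^{-1/2}.
\end{equation}
By unitarity $\sum_y\|PS_{1y}\|_F^2\ge1$. It follows that $\E\|PS_{12}\|_F^2\ge1/(2k)$ for large $k$.

The law of $S_{12}$ is invariant under left multiplication by the compact group generated by $\sK_1$ and the $e^{itc}$. The real span of this group is an algebra containing $\cA$ and $ic$. So the translates of $ic$ span $ic\cA+c^2\cA=P(i\cV+\cA)$. Now $N_{12}$ is the real inner product of $ic$ with $S_{12}$. The group average of $N_{12}^2$ is therefore a positive definite form in $PS_{12}$, and $\E N_{12}^2\ge\kappa'/k$.

Rotating the first two sites by $\pi/4$ exhibits $N_{12}$ as half the difference of two variables distributed as $N_{kk}$. Thus $\E N_{kk}^2\ge\kappa'/k$. Together with \eqref{eq:S4}, this gives
\[
\E\theta=O(k^{-1}),\qquad \E\theta^2\ge\kappa'/(2k),\qquad \E|\theta|^3=O(k^{-3/2}).
\]
Expanding $\E e^{-i\theta}$ proves the lemma.
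\end{proof}

Call a continuous $\sL_k$-invariant function $\chi$ on $\cM_k$ a \emph{harmonic} if $\chi(I)=1$ and $\chi(U\cdot S)=\widetilde\chi(U)\chi(S)$ for a character $\widetilde\chi$ of $\sG_k$. The orbit space $\sL_k\backslash\cM_k$ is a torus, and the harmonics are its characters. It suffices to show that the nonconstant ones have $\nu_k$-mean zero.

A finite point is $U\cdot I$ with $U=e^{i\arctan R}$, and $\widetilde\chi$ is trivial on $\sL_k$. So every harmonic equals $\chi_c$ for some $c\in\cC$.

Let $\chi_c$, $c\ne0$, be a harmonic on $\cM_{k-1}$, where $k\ge3$. Let $\beta$ be the average of $R\mapsto\chi_c(R^\circ)$ over $\sL_k$-orbits. The corner map is equivariant for $\sG_{k-1}\oplus I$, as is clear from the graphs. Since $\sL_k$ is normal, $\beta$ transforms under $\sG_{k-1}\oplus I$ by the character of $\chi_c$. Moreover $\sG_k=\sL_k(\sG_{k-1}\oplus I)$.

Hence either $\beta=0$, or $\beta/\beta(I)$ is a harmonic on $\cM_k$ with the same parameter $c$. In the second case $\beta(I)$ is the integral in Lemma~\ref{lem:phase}. In both cases
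\[
\int\chi_c\,d\nu_{k-1}=\int\beta\,d\nu_k=\beta(I)\int\chi_c\,d\nu_k .
\]
We iterate this identity, stopping if $\beta=0$. Since $\prod(1-\kappa/k)=0$, the left side vanishes. Therefore $\nu_k=\mu_k$ for all $k\ge2$.

\paragraph{Recovering the modes.}
By Lemma~\ref{lem:tail}, the modes with $s_j>T$ contribute to $k^{-1}R_k(0)$ a matrix whose Frobenius norm tends to $0$ in $L^2$ as $T\to\infty$, uniformly in $k$. Also $k^{-1}\Phi_i^\T\Phi_j\to\delta_{ij}I$. So for $\gamma\in\Gamma$ and Lipschitz $\phi$ vanishing near $0$,
\[
\tr\gamma\,\phi\big(k^{-1}R_k(0)\big)\longrightarrow\tr\gamma\,\phi(\Lambda^{-1})\quad\text{in probability.}
\]
The traces on the right determine the $s_j$ and the character of $\widetilde\Gamma$ on each eigenspace of $|\Lambda|$. The joint law of those on the left is determined by $\mu_k$. This proves Theorem~\ref{thm:modes}. \qed

\subsection{The Proof of Theorem~\ref{thm:det}}

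By Theorem~\ref{thm:modes}, $H$ is invertible with probability tending to $1$. Conjugate $H$ by a block diagonal matrix whose blocks are independently $I$ or $g$, with equal probability. This changes neither its law nor its modes. We may therefore replace $F_n$ by $F_n^\infty$, where
\[
F_n^T(E)=\det\big(I-n^{-1/2}\diag(\omega_xE)\,G^{\le T}\big),\qquad G^{\le T}=H^{-1}-G^{>T},
\]
and the $\omega_x$ are independent uniform signs, independent of $H$.

For finite $T$, the function $F_n^T$ is $\det(I-\Lambda_T^{-1}B_T^{(n)})$, formed with the modes of $H$ and with
\[
B^{(n)}_{ij}(E)=n^{-1/2}\sum_x\omega_x\psi_{xi}^\T E\psi_{xj}.
\]
Given $H$, the covariances of these sums are site averages of quartic polynomials in the amplitudes. By exchangeability, \eqref{eq:amp} and Theorem~\ref{thm:modes} at two sites, these averages converge to their Gaussian expectations. Lyapunov's condition follows from \eqref{eq:amp}. Thus $F_n^T$ converges in law to $\det(I-\Lambda_T^{-1}B_T)$, jointly with the modes and jointly in $T$ outside a countable set.

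It remains to remove the cutoff. Expand
\[
\det\big(I-\diag(t_xE)G^{\le T}\big)=\sum_{\alpha\in\{0,\dots,D\}^n}p_\alpha^T(E)\,t^\alpha ,
\]
and let $m(\alpha)$ be the number of sites with $\alpha_x\ne0$. If $q(t)=\sum_{l\le D}q_lt^l$ has coefficients in a Hilbert space, separating its even and odd parts gives
\[
\E\|q(n^{-1/2}\omega_1)\|^2\le(1+C/n)\|q_0\|^2+(C/n)\sum_{l\ge1}\|q_l\|^2 .
\]
Applying this in each variable, we obtain for arbitrary coefficients $p_\alpha$
\begin{equation}\label{eq:L2}
\E_\omega\Big|\sum_\alpha p_\alpha\,(n^{-1/2}\omega)^\alpha\Big|^2\le e^C\sum_\alpha(C/n)^{m(\alpha)}|p_\alpha|^2 .
\end{equation}

\begin{lemma}\label{lem:coef}
For every $\delta>0$ there is $K$ with the following property. For large $n$ and each $1\le T\le\infty$, with probability at least $1-\delta$,
\[
n^{-m}\sum_{m(\alpha)=m}|p_\alpha^T(E)|^2\le\big(K(1+\|E\|)^{2D}\big)^m\,\frac{m^{m/4}}{m!}\qquad\text{for all $m\ge1$ and $E\in\cE$.}
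\]
\end{lemma}

\begin{proof}
Put $p=4D+2$ and $M=m^{2p+4}$. Split $G^{\le T}=A'+A''$ into the contributions of $s_j\le M$ and $s_j>M$. Set
\[
a_x=\Big(1+\sum_{s_j\le M}\frac{\|\psi_{xj}\|^2}{s_j}\Big)\big(1+\|A_{xx}''\|\big),
\]
\[
\mathfrak a=\big(\avg_xa_x^{Dp}\big)^{1/p},\qquad
\mathfrak b=\big(\avg_{x,y}\|A''_{xy}\|^p\big)^{1/p}.
\]

The coefficient $p_\alpha^T$ is a signed sum of at most $2^{Dm}$ minors of $EA'+EA''$. These have size at most $Dm$ and use at most $D$ rows and $D$ columns at each site. Each is a signed sum of at most $4^{Dm}$ products of a minor of $EA'$ and the complementary minor of $EA''$.

The entries of $A'$ are inner products of vectors whose squared norm at site $x$ is at most $\sum_{s_j\le M}\|\psi_{xj}\|^2/s_j$. We bound the first minor by the Gram--Hadamard inequality, and expand the second over bijections. Apart from powers of $\|E\|$, a term with $r$ entries joining different sites is at most
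\[
\prod_xa_x^D\prod_{r\text{ edges }(x,y)}\|A''_{xy}\| .
\]

Each site occurs in at most $2D+1$ of these factors. Finner's form of H\"older's inequality \cite{Fi} says that on a product probability space, if each coordinate enters at most $N$ factors, the mean of the product is at most the product of the $L^N$ norms. So the root mean square of our term over $m$-tuples of sites is at most $\mathfrak a^m\mathfrak b^r$.

In a bijection, each row is matched to one of at most $D$ columns at its own site, or to one of at most $Dm$ others. Summing over bijections, and over the $D^m$ choices of nonzero exponents, we bound the left side of the lemma by
\[
\big(C(1+\|E\|)^{2D}\,\mathfrak a^2(1+m\mathfrak b)^{2D}\big)^m/m! .
\]

Choose $\delta_0>0$ so that $s_1\ge\delta_0$ with probability at least $1-\delta/2$. On this event, a dyadic sum of \eqref{eq:amp} together with Lemma~\ref{lem:tail} gives $\|\mathfrak a\|_r\le C_{r,\delta_0}(\log2m)^D$ for every $r$.

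By \eqref{eq:orth} and \eqref{eq:count}, $\E\avg_{x,y}\|A''_{xy}\|^2\le C/M$. Cauchy--Schwarz and Lemma~\ref{lem:tail} then give $\E\mathfrak b^p\le CM^{-1/2}=Cm^{-p-2}$. By Markov's inequality and a union bound, for $K_0$ large we have $\mathfrak a\le K_0m^{1/8}$ and $m\mathfrak b\le K_0$ for all $m$, outside a further event of probability $\delta/2$.
\end{proof}

Apply \eqref{eq:L2} to $F_n^\infty-F_n^T$, with $E$ in a bounded set. By Lemma~\ref{lem:coef}, the terms with $m(\alpha)>m_0$ are small with high probability when $m_0$ is large, uniformly in $n$ and $T$.

For $m(\alpha)\le m_0$, the coefficient $p^T_\alpha$ is one of finitely many polynomials in $E$ and in the entries of $G^{\le T}$ at $m(\alpha)$ sites. On $\{s_1\ge\delta_0\}$ these entries have bounded moments. By Lemma~\ref{lem:tail}, these terms tend to $0$ in probability as $n\to\infty$ and then $T\to\infty$.

For holomorphic functions, the $L^2$ norm on a ball controls the supremum on a smaller ball. So for all $r,\delta>0$,
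\[
\lim_{T\to\infty}\limsup_{n\to\infty}\mathbb P\Big(\sup_{\|E\|\le r}|F_n^\infty-F_n^T|>\delta\Big)=0 .
\]
Hence the functions $\det(I-\Lambda_T^{-1}B_T)$ are Cauchy in probability, the exceptional values of $T$ being covered by right continuity. Their limit $F$ is the limit in law of $F_n$.

Finally, on the event of Lemma~\ref{lem:coef}, \eqref{eq:L2} gives $\E_\omega|F_n^\infty(E)|^2\le\exp(K'(1+\|E\|)^{3D})$. Use Markov's inequality on balls of integer radius. With probability at least $1-2\delta$ we get $\log|F_n^\infty(E)|\le K''(1+\|E\|)^{3D}$ for all $E$. This closed condition passes to the limit, so $F$ has order at most $3D$. \qed

\subsection{The Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:real}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:herm} and Theorem~\ref{thm:det}, $f_n^2$ converges in law to $F(zE_*)$. On entire functions equal to $1$ at the origin, squaring is a homeomorphism onto a closed set, by Montel's theorem. So $f_n$ converges in law to $f$, and Hurwitz's theorem gives the convergence of the zeros. The law of $f$ does not involve $\xi$.

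To see that there are infinitely many zeros, write $\log F(zE_*)=-\sum_m\pi_mz^m/m$ near $0$. Then $\pi_m$ is the limit in probability of $\tr(\Lambda_T^{-1}B_T(E_*))^m$. By Hadamard's factorization, for $m>3D$ it is the sum of the $(-m)$th powers of the zeros of $f^2$. So if $f$ has fewer than $r$ distinct zeros, then
\[
\Delta_r=\det[\pi_{3D+1+a+b}]_{a,b=0}^{r-1}=0 .
\]

For $R\in\cH_k$ define $\Delta_r(R)$ in the same way from the numbers $\tr(E_*R)^m$. The nonzero eigenvalues of $E_*\tau$ are the reciprocal eigenvalues of an invertible $d\times d$ matrix of the class. So for generic real $t_x$, the matrix $E_*\diag(t_1\tau,\dots,t_k\tau)$ has some number $r\ge k$ of distinct nonzero eigenvalues. For this $r$, the Vandermonde formula shows that the polynomial $\Delta_r(R)$ is not identically zero.

Since $R_k(0)$ has law $\mu_k$, we have $\Delta_r(R_k(0))\ne0$ almost surely. Condition on the modes. By \eqref{eq:R} there are amplitudes $\Phi$, supported on finitely many modes, with $\Delta_r(\Phi\Lambda^{-1}\Phi^\T)\ne0$. Put $B^0(E)=\Phi^\T E\Phi$.

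The blocks of $B$ belonging to different unordered pairs $\{i,j\}$ are independent. Moreover $B^0$ lies in the support of the restriction of $B$ to those finitely many modes, since that support is the span of the arrays $\varphi_i^\T E\varphi_j$. So $B=tB^0+B'$, where $t$ is a nondegenerate Gaussian variable independent of $B'$.

For large $T$, the trace $\tr(\Lambda_T^{-1}B_T(E_*))^m$ is a polynomial in $t$ of degree at most $m$, and its $t^m$ coefficient is $\tr(E_*\Phi\Lambda^{-1}\Phi^\T)^m$. Passing to an almost surely convergent subsequence and using Fubini's theorem, we see that the same is true of $\pi_m$. Hence $\Delta_r$ is a polynomial in $t$ with leading coefficient $\Delta_r(\Phi\Lambda^{-1}\Phi^\T)\ne0$. It is almost surely nonzero, and $k$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:real}]
In the setting of Section~\ref{sec:real}, the $s_j$ are $\sqrt n$ times the singular values of $X$. We have $\sigma_j=\R^2$ and $J=P_1$, and $\varphi_j=\diag(u_j,v_j)$ has independent standard normal entries. The products $u_iv_j$ are orthonormal, so $JB_{ij}(P_1)=\diag(b_{ji},b_{ij})$. Therefore
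\[
\det\big(I-z\Lambda_T^{-1}B_T(P_1)\big)=\det[\delta_{ij}-zb_{ij}/s_i]^2 .
\]
For Gaussian entries and even $n$, the kernels computed in \cite{BS} converge locally uniformly near the origin to the real bulk kernel. The eigenvalues therefore converge in law to that Pfaffian process. By Theorem~\ref{thm:det} and Hurwitz's theorem, they also converge to the stated zero set.
\end{proof}

\appendix
\section{The Resolvent on the Imaginary Axis}\label{app}

Here we prove Lemma~\ref{lem:local}. Put $\eta=L/n$, $G=G(iL)$ and $\overline G=\avg_xG_{xx}$. For $L>n$ we have $\|G\|\le1$, which gives the first estimate, so at first we take $L\le n$.

Let $\Pi(M)=\frac1{2D}\sum_\gamma\tr(\gamma^{-1}M)\gamma$. Writing the projections onto $\cA$ and $\cV$ as averages over $\Gamma$, we find for isotropic $a\in\cA$ and $h\in\cV$ that
\[
\E\,a^\T Ma=\Pi(M),\qquad \E\,hMh^\T=\frac1{2D}\sum_\gamma\epsilon(\gamma)\tr(\gamma^{-1}M)\gamma .
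\]
If $\epsilon(\gamma)=-1$, then $\gamma$ exchanges the $\pm\lambda$ eigenspaces of $H$, and so $\tr\gamma\phi(H)=\phi(0)\tr\gamma=0$ for every function $\phi$. Both expectations therefore equal $Q=\Pi(\overline G)$ when $M=\overline G$. The real and imaginary parts of $Q$ are symmetric, lie in the span of $\ker\epsilon$, and commute with that span. Thus $Q$ is normal, and $\im Q\ge0$.

Let $m$ be the root of $1+(i\eta+m)m=0$ in the upper half plane. It is purely imaginary, $|m|\le1$, $|m-i|\le\eta$, and the other root is $1/m$. Define $\Upsilon_x$ by
\begin{equation}\label{eq:schur}
G_{xx}^{-1}=-i\eta-Q+\Upsilon_x=m^{-1}-(Q-m)+\Upsilon_x .
\end{equation}
Multiply by $G_{xx}$, average over $x$ and apply $\Pi$. This gives $(Q-m)(Q-1/m)=\Pi(\avg_x\Upsilon_xG_{xx})$. The spectrum of $Q$ is at distance at least $1$ from $1/m$, so
\begin{equation}\label{eq:stab}
\|Q-m\|\le C\avg_x\|\Upsilon_x\|\,\|G_{xx}\| .
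\end{equation}

Let $G^{(x)}$ be the resolvent with site $x$ deleted. The difference $G-G^{(x)}$ has rank at most $D$ and norm at most $2/\eta$. So by Schur's formula, $\Upsilon_x$ is the sum of $n^{-1/2}h_{xx}$, an error $O(1/L)$, and a centered quadratic form in the independent blocks $h_{xy}$.

The conditional $L^p$ norm of this form is at most $C_pn^{-1}\|G^{(x)}\|_F$, by the usual moment inequality for quadratic forms. By the identity $G^*G=\eta^{-1}\im G$, applied to $G^{(x)}$, this is at most $C_p(1+\|Q\|)^{1/2}L^{-1/2}$. Hence
\[
u_x(L)=L^{1/2}(1+\|Q\|)^{-1/2}\|\Upsilon_x\|
\]
has bounded moments, uniformly in $1\le L\le n$.

Consider the scales $L'\in\{L,2L,4L,\dots\}$. The variables
\[
v_x=\max_{L'\le n}(L')^{-1/4}u_x(L'),\qquad V=1+\avg_xv_x^5
\]
have bounded moments. Since $\|\partial_\eta G_{xx}\|\le\|G_{xx}\|/\eta$, we have
\begin{equation}\label{eq:mono}
\|G_{xx}(iL')\|\le(L''/L')\,\|G_{xx}(iL'')\|\qquad\text{for }L'\le L''.
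\end{equation}

We claim that for a large constant $K$, we have $\|Q-m\|\le1/4$ at every scale with $KV^4\le L'\le n$. Suppose this is known at the larger scales up to $n$. At any scale $L''\ge\max\{2L',(6v_x)^4\}$ we then have $\|G_{xx}\|\le2$, either by \eqref{eq:schur} or because $L''>n$.

By \eqref{eq:mono}, at scale $L'$ we get $\|G_{xx}\|\le C(1+v_x^4/L')$, and so $\|Q\|\le C$. Now \eqref{eq:stab} gives $\|Q-m\|\le CV(L')^{-1/4}\le1/4$. The claim follows by downward induction.

The claim, \eqref{eq:schur} and \eqref{eq:mono} give $\|G_{xx}(iL)\|\le C(V^4+v_x^4)$. So $G_{xx}$ and $Q$ have bounded moments, and $\|\Upsilon_x\|_p\le C_pL^{-1/2}$. Using \eqref{eq:stab} and \eqref{eq:schur} once more, we obtain
\[
\|Q-m\|_p+\|G_{xx}-m\|_p\le C_pL^{-1/2}.
\]

Now let $L\ge1$ be arbitrary, and let $w,w'$ be distinct leads. Given $H$, the quantities $w^\T Gw-Q$, $w^\T Gw'$ and $w^\T Ge_x$ are centered forms in independent blocks. Their conditional $L^p$ norms are bounded by $C_pn^{-1}\|G\|_F$ or $C_pn^{-1/2}\|Ge_x\|_F$. Both bounds are $O(L^{-1/2})$ in $L^p$, again because $G^*G=\eta^{-1}\im G$.

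Finally, for $x\ne y$,
\[
G_{xy}=-G_{xx}\,n^{-1/2}\sum_{y'\ne x}h_{xy'}G^{(x)}_{y'y}.
\]
The last sum is of the kind just estimated, with the minor in place of $H$. \qed

\end{document}
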